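\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
 {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
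\newcommand{\ii}{\mathrm i}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Br}{\mathrm{Br}}

\title[Stability spaces of Dynkin quivers]{Exceptional sequences and the stability spaces of Dynkin quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a quiver of type $A$, $D$ or $E$ with Weyl group $W$ and reflection representation $V$. We prove that the space of stability conditions on the derived category of $Q$ is biholomorphic to $V/W\cong\CC^n$, with central charges given by oscillatory integrals. Almost every ray of $V/W$ ends in stability conditions whose stable modules form a complete exceptional sequence, and this realizes the braid group action by wall crossing and the Garside element by a half turn. For every $N\ge3$ we also prove that the stability space of the $N$-Calabi--Yau category of $Q$ is the universal cover of $V^{\reg}/W$, with central charges given by periods. The proofs do not use the classification.
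\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The complete exceptional sequences of a Dynkin quiver $Q$ form a finite set on which the braid group acts transitively \cite{CB}. For linear $A_n$, Igusa and Sen \cite{IS} drew this set as the set of rooted labeled forests and described the braid moves and the Garside element $\Delta$ on the forests. In general, if $Q$ has $n$ vertices, Weyl group $W$ and Coxeter number $h$, the set has $n!h^n/|W|$ elements \cite{De}, \cite{ONSFR}. This is also the number of ``Stokes regions'' in the orbit space of $W$, which is the base of the versal deformation of the simple singularity of type $Q$ \cite{Lo}.

It has been expected for about twenty years that the orbit space itself can be recovered from the representations of $Q$, as their space of Bridgeland stability conditions. Versions of this conjecture and of its Calabi--Yau analogue are discussed in \cite{Ta}, \cite{KST}, \cite{Br3}, \cite{BQS}, \cite{IQ}. The purpose of this paper is to prove both.

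Let $\cD$ be the bounded derived category of $Q$ and let $V=\Hom(K_0(\cD),\CC)$. Basic invariants of $W$, of degrees $d_1\le\dots\le d_n=h$, give a map $\pi:V\to Y=V/W=\CC^n$. Scalars act on $Y$ by $t\cdot y=(t^{d_k}y_k)$. The Coxeter transformation has an eigenvector $v_0$ with eigenvalue $e^{2\pi\ii/h}$ and $\pi(v_0)=\mathbf e=(0,\dots,0,1)$. Expand the local inverse of $\pi$ at $v_0$ as $\pi^{-1}(\mathbf e+y)=\sum b_m(y)$, where $b_m(t\cdot y)=t^mb_m(y)$, and put
\begin{equation}\label{eq: series}
 Z(y)=\sum_{m\not\equiv1\ (h)}\Gamma\Big(1+\frac{1-m}h\Big)\,b_m(y)\ \in V .
\end{equation}
This is an entire function whose components are, up to a constant, the oscillatory integrals of the singularity. The vector $Z(0)$ is the central charge of the stability condition $\sigma_0$ of \cite{KST}, for which all indecomposable objects are stable.

\begin{customthm}{A}\label{thm A}
(Theorem \ref{thm: main}) There is a unique biholomorphic map
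\[
 \Phi:V/W\longrightarrow\Stab(\cD)
\]
so that $\Phi(0)=\sigma_0$ and the central charge of $\Phi(y)$ is $Z(y)$.
\end{customthm}

In particular $\Stab(\cD)\cong\CC^n$, and it inherits the Frobenius structure and the Euler flow of $V/W$. The flow leads to exceptional sequences. The line $y+z\mathbf e$ meets the discriminant at $n$ values of $z$. A \emph{Stokes region} is a component of the set of $y$ for which these values have distinct imaginary parts.

\begin{customthm}{B}\label{thm B}
(Theorem \ref{thm: exc}, Corollary \ref{cor: braid}) If $y$ lies in a Stokes region and $t>0$ is large, then the $\Phi(t\cdot y)$-stable modules, in order of increasing phase, form a complete exceptional sequence. This is a bijection from Stokes regions to complete exceptional sequences. Crossing a wall performs a braid move, and $y\mapsto e^{-\pi\ii/h}\cdot y$ performs $\Delta$.
\end{customthm}

For $N\ge3$ let $\cD_N$ be the $N$-Calabi--Yau category of $Q$, with the action of the Artin group $\Br$ of $W$ by spherical twists, and let $\Stab^\circ(\cD_N)$ be the component of its stability space which contains the standard heart. Let $V^{\reg}$ be the complement of the reflecting hyperplanes.

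\begin{customthm}{C}\label{thm C}
(Theorem \ref{thm: CY}) There is a $\Br$-equivariant biholomorphic map from the universal cover of $V^{\reg}/W$ onto $\Stab^\circ(\cD_N)$. Its central charges are the periods of the $N$-dimensional simple singularity of type $Q$. Thus
\[
 \Stab^\circ(\cD_N)/\Br\cong V^{\reg}/W .
\]
\end{customthm}

In type $A_2$, Theorems \ref{thm A} and \ref{thm C} are due to Bridgeland, Qiu and Sutherland \cite{BQS}. In type $A_n$, Theorem \ref{thm A} is due to Haiden, Katzarkov and Kontsevich \cite{HKK} and Theorem \ref{thm C} to Ikeda \cite{Ik1}, after Bridgeland and Smith \cite{BS} had treated $N=3$. The proofs for $A_n$ identify stable objects with saddle connections on a flat surface. That method also reaches type $D$ in some cases \cite{BS}. As far as we know, both theorems were open for $E_6,E_7,E_8$. The case $N=2$, where the period map is linear, is known in all types \cite{Br2}, \cite{BT}. Qiu and Woolf \cite{QW} proved that all these stability spaces are contractible, and we use their results. The bijection in Theorem \ref{thm B} is, on the level of roots, that of Looijenga and Deligne \cite{Lo}, \cite{De}. Its description by stable objects is of the kind proposed by Halpern-Leistner \cite{HL}.

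We use no surface. The period map can be lifted to the stability space by hand over the Coxeter plane, where it is given by Bessel functions (section \ref{sec: Coxeter}). This is a rank two computation, as in \cite{BQS}; compare the foldings of \cite{DHL}. Masses and phases are plurisubharmonic functions (section \ref{sec: stab}), and so a Hartogs argument extends the lift from a neighborhood of this plane to the whole space. A volume estimate shows that the lift is proper (section \ref{sec: iso}). Section \ref{sec: periods} contains what we need about $Z$, and section \ref{sec: CY} carries out the same plan for $\cD_N$.

\section{Stability conditions}\label{sec: stab}

We fix the notation and collect some estimates which hold for $\cD$ and $\cD_N$ alike. The ground field is algebraically closed. We assume $n\ge2$, since the case $n=1$ is immediate.

\subsection{The categories}\label{ss: categories}

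The categories do not depend on the orientation of $Q$. So, we assume that the vertex set is $I_0\sqcup I_1$ and that all arrows go from $I_0$ to $I_1$. The Auslander--Reiten quiver of $\cD$ is a union of \emph{columns} $L_k=\{X_{i,k}:i\in I_{k\bmod2}\}$, $k\in\ZZ$, with triangles
\begin{equation}\label{eq: mesh}
 X_{i,k-1}\to\bigoplus_{j\sim i}X_{j,k}\to X_{i,k+1}\to X_{i,k-1}[1],
\end{equation}
where $j\sim i$ means that $i,j$ are adjacent \cite{Ha}. We have $L_{k+h}=L_k[1]$ and $\Hom(L_k,L_l)=0$ for $k>l$. We number the columns so that the simple modules are $X_{i,0}$ and $X_{j,1}[-1]$. Two consecutive columns $(L_k,L_{k+1})$ form a complete exceptional sequence. The only nonzero graded morphism spaces between distinct terms of it are the one dimensional spaces $\Hom(X_{i,k},X_{j,k+1})$, $j\sim i$, in degree $0$.

For $N\ge3$, $\cD_N$ is the derived category of finite dimensional modules over the Ginzburg algebra of degree $N$. There is an exact functor $\cD\to\cD_N$ which preserves the simple modules and satisfies
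\begin{equation}\label{eq: Hom}
 \Hom^k_{\cD_N}(E,F)=\Hom^k_{\cD}(E,F)\oplus\Hom^{N-k}_{\cD}(F,E)^*
\end{equation}
\cite{Ke}, \cite{KQ}. We omit this functor from the notation and use it to identify the Grothendieck groups. We put $\cD_\infty=\cD$.

Let $M_N=\Stab^\circ(\cD_N)$ for $3\le N\le\infty$. For $\sigma=(Z,\cP)\in M_N$ and $E\ne0$, let $\phi^+(E)$, $\phi^-(E)$ be the largest and smallest phases of the Harder--Narasimhan factors $A_j$ of $E$, and let $m(E)=\sum|Z(A_j)|$ be the \emph{mass}. An element $w\in\CC$ acts on $M_N$ by adding $w$ to $\log m+\pi\ii\phi^{\pm}$. We use the following known facts.
\begin{enumerate}
\item[(S1)] The heart of any $\sigma\in M_N$ has finite length, $n$ simple objects and finitely many torsion classes, hence finitely many bricks. The space $M_N$ is contractible and $M_\infty$ is all of $\Stab(\cD)$ \cite{QW}.
\item[(S2)] The central charge is a local biholomorphism $M_N\to V$ \cite{Br1}. The topology is given by the metric $\sup_E\max(|\delta\phi^\pm(E)|,|\delta\log m(E)|)$, where $\delta$ denotes the difference of the values at two points, and this metric is complete \cite{Wo}.
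\item[(S3)] Stability of an object is an open condition and semistability is a closed condition. For a triangle $E'\to E\to E''$ we have $m(E)\le m(E')+m(E'')$ \cite{Ik2}.
\end{enumerate}
A \emph{lift} of a map to $V$ means a continuous lift to $M_N$. Two lifts over a connected set which agree at one point are equal.

\subsection{Masses and phases}

For $\sigma\in M_N$ and $\xi\in V$ put
\[
 \|\xi\|_\sigma=\sup_E\frac{|\xi(E)|}{m(E)},\qquad
 \omega(\sigma)=\sup_{E_1,\dots,E_n}\frac{|\det([E_1],\dots,[E_n])|}{m(E_1)\cdots m(E_n)},\qquad
 \sys(\sigma)=\inf_Em(E).
\]
Breaking objects into their stable factors shows that each extremum is attained on stable objects, of which there are finitely many up to shift. The \emph{speed} of a path $\sigma_r=(Z_r,\cP_r)$ is $\|Z_r'\|_{\sigma_r}$.

\begin{lem}\label{lem: Lipschitz}
Let $E\neq0$ and $\xi\ne0$.
\begin{enumerate}
\item Along a $C^1$ path of speed at most $A$, the functions $\log m(E)$, $\pi\phi^\pm(E)$, $\log\|\xi\|$, $\frac1n\log\omega$ and $\log\sys$ are $A$-Lipschitz. For $\pi\phi^\pm(E)$ it suffices that $|\im(Z_r'(F)/Z_r(F))|\le A$ for all $\sigma_r$-stable $F$.
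\item The functions $\log m(E)$, $\phi^+(E)$, $-\phi^-(E)$, $\log\|\xi\|$ and $\log\omega$ are plurisubharmonic on $M_N$.
\end{enumerate}
\end{lem}

\begin{proof}
All these functions are continuous by (S2). The stable factors $F_j$ of $E$ at $\sigma$ stay stable near $\sigma$. So, near $\sigma$ we have $m(E)\le\sum|Z(F_j)|$ and $\phi^+(E)\le\max\phi(F_j)$, with equality at $\sigma$. This bounds the upper derivatives of $\log m(E)$ and $\pi\phi^+(E)$ by $A$ in both directions along the path. The function $-\phi^-(E)$ is similar, and the rest of (1) follows from the statement about masses.

For (2) it suffices to touch each function from below at $\sigma$ by a plurisubharmonic function. If $A_j$ are the Harder--Narasimhan factors of $E$ at $\sigma$, then near $\sigma$ we have $m(E)=\sum m(A_j)\ge\sum|Z(A_j)|$ and $\phi^+(E)=\phi^+(A_1)\ge\frac1\pi\arg Z(A_1)$, and dually for $\phi^-$. For $\log\|\xi\|$ use $\log|\xi(F)/Z(F)|$, where $F$ is a stable object attaining the supremum at $\sigma$. The same works for $\log\omega$.
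\end{proof}

\begin{lem}\label{lem: lifting}
Let $\sigma=(Z,\cP)\in M_N$.
\begin{enumerate}
\item A path $[0,1)\to M_N$ of bounded speed converges.
\item The ball $\{Z+\xi:\|\xi\|_\sigma<\frac12\}$ has a lift through $\sigma$.
\item If the disc $w\mapsto Z+w\xi$, $|w|<1$, has a lift $\sigma_w$ through $\sigma$, then $\|\xi\|_\sigma\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from Lemma \ref{lem: Lipschitz} and completeness. Along a lift of $r\mapsto Z+r\xi$, the same lemma shows that $1/\|\xi\|$ is $1$-Lipschitz. So, the radii of the ball in (2) lift, and therefore the ball lifts.

For (3) let $u(w)=1/\|\xi\|_{\sigma_w}$. This is the minimum of $|w-w_F|$, where $F$ runs over the $\sigma_w$-stable objects with $\xi(F)\neq0$ and $w_F=-Z(F)/\xi(F)$. Suppose $u(0)<q<1$. Then $u(w)+q|w|$ has a minimum in the interior of the disc $|w|\le u(0)/q$. But moving from there towards the nearest $w_F$ decreases $u$ at least at unit rate, since $F$ stays stable. This is a contradiction.
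\end{proof}

\begin{prop}\label{prop: Stein}
$M_\infty$ is a Stein manifold.
\end{prop}

\begin{proof}
Every object of $\cD$ is a sum of shifts of the finitely many indecomposable modules $X$. By (S2), the functions $\phi^\pm(X),\log m(X)$ therefore embed $M_\infty$ as a closed subset of a Euclidean space. Choose $\xi\in V^{\reg}$. Since $m(X)\ge|\xi(X)|/\|\xi\|$, the maximum of $\log\|\xi\|$ and of all $\phi^+(X)$, $-\phi^-(X)$, $\log m(X)$ is an exhaustion function. Adding $|Z|^2$ makes it strictly plurisubharmonic. A complex manifold with a continuous strictly plurisubharmonic exhaustion is Stein \cite{Na}.
\end{proof}

\subsection{Stability conditions given by exceptional sequences}

Suppose that finitely many objects generate a triangulated category, that they have only scalar endomorphisms, and that there are no other morphisms of degree $\le0$ among them. Then they are the simple objects of a bounded heart \cite[1.3.14]{BBD}. A bounded heart which contains another one is equal to it. The next two lemmas apply these facts in the manner of Macr\`\i\ \cite{Ma}.

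\begin{lem}\label{lem: chart}
Let $0<\phi'-\phi<N\le\infty$. For any choice of masses there is a unique stability condition for which the objects of $L_k$ and $L_{k+1}$ are semistable with these masses and with phases $\phi$ and $\phi'$ respectively. These objects are then stable, and the stability condition depends continuously on the data.
\end{lem}

\begin{proof}
Choose an integer $r$ with $1\le r\le N-1$ and $|\phi'-\phi-r|<1$. By \eqref{eq: Hom}, $L_k\cup L_{k+1}[-r]$ is the set of simple objects of a bounded heart. Their phases lie in an open interval of length one. The stability condition must have this heart on this interval. This determines it and shows that it exists. The same $r$ and the same interval serve for nearby data.
\end{proof}

For finite $N$ we only use $k=0$. Then $r=1$ gives the standard heart, so these stability conditions lie in $M_N$.

\begin{lem}\label{lem: separated}
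Let $\sigma\in M_\infty$ and let $(E_1,\dots,E_n)$ be a complete exceptional sequence of semistable objects. Suppose $\phi(E_j[l])-\phi(E_i)\ge2$ whenever $i\ne j$ and $\Hom(E_i,E_j[l])\ne0$. Then the stable objects are exactly the shifts of the $E_i$.
\end{lem}

\begin{proof}
Shift the $E_i$ into $\cP(0,1]$. Then there are no morphisms of degree $\le1$ between distinct ones. So, they are the simple objects of a semisimple bounded heart, which must be $\cP(0,1]$.
\end{proof}

\begin{lem}\label{lem: light}
There is an $\varepsilon>0$ with the following property. Let $\sigma\in M_\infty$ and let $L,L'$ be consecutive columns, in either order. Suppose that the objects of $L$ are semistable and $|Z(E)|\le\varepsilon|Z(E')|$ for all $E\in L$, $E'\in L'$. Then the objects of $L$ are stable and, for all $\xi\in V$,
\begin{equation}\label{eq: norm bound}
 \|\xi\|_\sigma\le2\max_{E\in L\cup L'}|\xi(E)/Z(E)| .
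\end{equation}
\end{lem}

\begin{proof}
An indecomposable $F$ lies in a triangle whose other terms $F_L,F_{L'}$ are sums of shifts of objects of $L$ and $L'$. Choose $\varepsilon$ so that $F_L$ never has more than $1/4\varepsilon$ summands. If $F_{L'}=0$ then $F$ is a shift of an object of $L$. Otherwise, let $S$ be the sum of $|Z|$ over the summands of $F_{L'}$. By (S3), $m(F)\ge m(F_{L'})-m(F_L)\ge\frac34S$, while $|\xi(F)|$ is at most $\frac54S$ times the maximum in \eqref{eq: norm bound}. This proves \eqref{eq: norm bound}. It also shows that such an $F$ is too heavy to be a stable factor of $E\in L$. So, a stable subobject of $E$ of the same phase is a shift of an object of $L$. Since it maps nontrivially to $E$, it is $E$.
\end{proof}

\section{The period map}\label{sec: periods}

We write $Z$ as a Laplace transform and compute its asymptotics and its Jacobian. The facts in this section are classical in singularity theory (see \cite{Lo}, \cite{Du}, \cite{Be}). We include proofs in the form that we need.

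\subsection{Lines in the orbit space}

The roots are the classes of the indecomposable objects of $\cD$. We regard them as linear forms on $V$. Let $\mu_i>0$ satisfy $\sum_{j\sim i}\mu_j=2\cos(\pi/h)\mu_i$. By \eqref{eq: mesh}, the formula
\[
 v_0(X_{i,k})=\mu_i\,e^{\pi\ii k/h}
\]
defines a vector $v_0\in V^{\reg}$. Composition with $\tau^{-1}$ is a Coxeter element $c\in W$. It has no nonzero fixed vector, and $cv_0=\zeta v_0$ with $\zeta=e^{2\pi\ii/h}$. Let $\pi=(f_1,\dots,f_n)$. For $k<n$ we have $d_k<h$, so $f_k(v_0)=0$. We scale $f_n$ so that $\pi(v_0)=\mathbf e$.

For $y\in Y$ and $|z|$ large, the line $y+z\mathbf e$ lifts to $V$ by
\[
 s_y(z)=z^{1/h}\,\pi^{-1}(\mathbf e+z^{-1/h}\cdot y)=\sum_m b_m(y)z^{(1-m)/h}.
\]
One counterclockwise turn of $z$ changes $s_y$ into $cs_y$, since both are lifts asymptotic to $\zeta z^{1/h}v_0$. Thus $cb_m=\zeta^{1-m}b_m$, and $b_m=0$ when $m\equiv1$ modulo $h$.

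\begin{defn}
Let $\gamma_\infty$ be the path which comes from $+\infty$ with $\arg z=0$, goes once counterclockwise around a large circle and returns. We define
\[
 Z(y)=(c-1)^{-1}\int_{\gamma_\infty}e^{-z}s_y(z)\,dz .
\]
\end{defn}

This is an entire function of $y$ with $Z(y+w\mathbf e)=e^wZ(y)$. Hankel's formula for the gamma function gives \eqref{eq: series}. We let $\sigma_0\in M_\infty$ be the stability condition with central charge $Z(0)=\Gamma(1+1/h)v_0$ for which the objects of $L_k$ are stable of phase $k/h$.

The discriminant $D=\prod_{\alpha>0}\alpha^2$ is a polynomial on $Y$ of weighted degree $nh$ with $D(\mathbf e)\ne0$. So, $D(y+z\mathbf e)=D(\mathbf e)\prod_{j=1}^n(z-a_j)$. We call $a_1,\dots,a_n$ the \emph{singular points} of $y$. Those of $t\cdot y$ are $t^ha_j$. The function $s_y$ continues along every path which avoids the singular points, and it has a limit at each of them. Let $J$ be the Jacobian matrix of $\pi$, let $\Xi$ be the matrix with columns $\xi_k=\operatorname{grad}f_k$, and let $U=J\Xi$. The entries of $U$ are polynomials on $Y$, and $\det U$ is a nonzero multiple of $D$.

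\begin{lem}\label{lem: singular points}
\begin{enumerate}
\item The map sending $y$ to its multiset of singular points is finite and open. Only $y=0$ has all singular points equal to $0$.
\item At a simple singular point $a$, exactly one pair of roots $\pm\alpha$ vanishes on a given branch of $s_y$. The function $\alpha(s_y)^2$ has a simple zero at $a$, and the local monodromy is the reflection $r_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
If $0$ is the only singular point, the limit of $s_y$ at $0$ is fixed by $c$. So, it is $0$, and $y=0$. A weighted homogeneous polynomial map $\CC^n\to\CC^n$ with trivial zero fiber is finite and open. This gives (1). At a point on two reflecting hyperplanes, $\Xi$ and $U$ have corank at least two, so $D$ vanishes to order at least two. Near a point on only one hyperplane, $\alpha^2$ is a local equation of the discriminant in $Y$. This gives (2).
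\end{proof}

\subsection{Vanishing roots}

From now on $\lambda$ stands for $t^h$, with $\arg\lambda=h\arg t$.

\begin{prop}\label{prop: thimble}
Suppose that the singular points of $y$ are distinct. Let $p$ be a path from a singular point $a$ to infinity which ends in the direction $\arg z=-\psi$, and let $\alpha$ vanish at $a$ on the branch of $s_y$ given by this argument. Then
\begin{equation}\label{eq: thimble}
 Z(t\cdot y)(\alpha)=t\lambda\int_pe^{-\lambda z}\alpha(s_y(z))\,dz\qquad\text{for }|\arg\lambda-\psi|<\pi/2 .
\end{equation}
The roots which vanish along disjoint paths from the $n$ singular points to $+\infty$ are linearly independent.
\end{prop}

\begin{proof}
For a loop $\gamma$ based at $+\infty$, let $\rho(\gamma)\in W$ be the monodromy of $s_y$ and let $F(\gamma)=\int_\gamma e^{-z}s_y\,dz$. Then $F(\gamma\gamma')=F(\gamma)+\rho(\gamma)F(\gamma')$. For the loop which goes around $a$ along a path $p$ from $a$ to $+\infty$ we get
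\[
 F(\gamma)=(r_\alpha-1)\int_pe^{-z}s_y\,dz .
\]
Disjoint paths give generators $\gamma_1,\dots,\gamma_n$ of the fundamental group with product $\gamma_\infty$. The product of their reflections is $c$, which has no fixed vector. So, their roots are independent, and there is a $Z'\in V$ with $F(\gamma_j)=(\rho(\gamma_j)-1)Z'$ for all $j$. By the cocycle identity, $F(\gamma)=(\rho(\gamma)-1)Z'$ for all $\gamma$. Taking $\gamma=\gamma_\infty$ gives $Z'=Z(y)$. This proves \eqref{eq: thimble} for $t=1$, $\psi=0$. The case $t>0$ follows from $s_{t\cdot y}(\lambda z)=ts_y(z)$. The general case follows by analytic continuation in $\log t$, turning the end of $p$ along a large circle.
\end{proof}

If $p$ is a ray and $|\arg\lambda-\psi|\le\pi/4$, Watson's lemma gives
\begin{equation}\label{eq: Watson}
 Z(t\cdot y)(\alpha)=t\lambda^{-1/2}e^{-\lambda a(y)}\big(C_\alpha(y)+O(1/|\lambda|)\big),
\end{equation}
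where $C_\alpha$ is holomorphic and nowhere zero. The estimate is locally uniform in $y$, so it may be differentiated in $y$.

\subsection{The Jacobian}

\begin{prop}\label{prop: Jacobian}
$\det dZ(y)=C\,e^{-(a_1+\dots+a_n)}$ for a constant $C\ne0$.
\end{prop}

\begin{proof}
The matrix $\Psi=J(s_y(z))^{-1}$ has columns $\partial s_y/\partial y_k$. At $y=0$ these are the columns of $J(v_0)^{-1}$ times $z^{(1-d_k)/h}$. So, $dZ(0)$ is $J(v_0)^{-1}$ with its columns multiplied by $\Gamma(1+(1-d_k)/h)$, and $C=\det dZ(0)\ne0$.

The entries of $U$ have degree less than $2h$. So, $U(y+z\mathbf e)=U+zU_1$ with $U_1$ invertible and $\tr UU_1^{-1}=-\sum a_j$. We have $\Xi(s_y)=\Psi(U+zU_1)$. Its derivative in $z$ is $\Psi P$, where $P$ is $J$ times the derivative of $\Xi$ along the vector field $J^{-1}\mathbf e$ on $V$. The entries of $P$ are invariant rational functions with at most simple poles on the hyperplanes. So, they are polynomials on $Y$. Their degrees $d_i+d_j-2-h$ are less than $h$. So, $P$ does not depend on $z$.

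Put $G(\lambda)=\int_{\gamma_\infty}e^{-\lambda z}\Psi\,dz$ for $\lambda>0$. Integration by parts gives $G'=G(U-P/\lambda)U_1^{-1}$. Since $(c-1)\,dZ(t\cdot y)=t\lambda\,G(\lambda)\operatorname{diag}(t^{-d_k})$, it follows that $\det dZ(t\cdot y)=At^be^{-\lambda\sum a_j}$ with $A,b$ independent of $t$. Letting $t\to0$ gives $b=0$ and $A=C$.
\end{proof}

\section{The Coxeter plane}\label{sec: Coxeter}

Let $\Omega$ be the set of $y\in Y$ for which the path $r\mapsto Z(r\cdot y)$, $0\le r\le1$, has a lift starting at $\sigma_0$, and let $\Phi(y)$ be the end of the lift. Then $\Omega$ is an open neighborhood of $0$ and $\Phi:\Omega\to M_\infty$ is holomorphic. In this section we show that $\Omega$ contains an open set of complete $\CC^*$-orbits.

\subsection{One orbit}\label{ss: one orbit}

The \emph{Coxeter plane} $\Pi_0$ consists of the vectors $av_0-b\bar v_0$. The product of the reflections in the roots of $L_0$ exchanges $a$ and $b$, and $c$ multiplies them by $\zeta^{\pm1}$. So, the invariants of $W$ restrict to polynomials in $ab$ and $a^h+b^h$. Put $x(\theta)=e^{\theta/h}v_0-e^{-\theta/h}\bar v_0$. Then there is a point $y_*\in Y$ so that
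\begin{equation}\label{eq: Chebyshev}
 \pi(x(\theta))=y_*+(2\cosh\theta)\mathbf e,\qquad x(\theta)(X_{i,k})=2\mu_i\sinh\frac{\theta+\pi\ii k}h .
\end{equation}
Thus $s_{y_*}(2\cosh\theta)=x(\theta)$. The singular points of $y_*$ are $\pm2$. The roots which vanish at $\theta=-\pi\ii k$ are, up to sign, the classes of the objects of $L_k$.

These roots are pairwise orthogonal. So, their squares belong to a system of local coordinates on $Y$. Hence, for $E\in L_k$, the function $s_y(z)(E)^2$ is holomorphic for $(y,z)$ near $(y_*,2(-1)^k)$. By \eqref{eq: Chebyshev} it has a simple zero $z=a_E(y)$, which depends holomorphically on $y$. By continuity, \eqref{eq: thimble} holds for $E$ and all $y$ near $y_*$.

Let $\Sigma_k$ be the sector of all $t$ for which $\vartheta=\arg\lambda-k\pi$ lies in $[0,\pi]$. The half strip $\re\theta>0$, $-(k+1)\pi<\im\theta<-k\pi$ maps onto a half plane in $z$. For $t\in\Sigma_k$, the rays with $\psi=k\pi+\frac\pi4+\frac\vartheta2$ point into this half plane. Using these rays, we see that \eqref{eq: Watson} holds for all $E\in L_k\cup L_{k+1}$, uniformly for $t\in\Sigma_k$ and $y$ near $y_*$.

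\begin{prop}\label{prop: orbit}
$t\cdot y_*\in\Omega$ for all $t\in\CC$. For $t\in\Sigma_k$, the objects of $L_k$ and $L_{k+1}$ are $\Phi(t\cdot y_*)$-stable, with phases $\phi$ and $\phi'$ which satisfy
\begin{equation}\label{eq: gap}
 \pi/h\le\pi(\phi'-\phi)-4|\lambda|\sin\vartheta\le\pi/2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq: thimble}, \eqref{eq: Chebyshev} and one integration by parts,
\[
 Z(t\cdot y_*)(X_{i,k})=\frac{2\mu_it}h\,K_{1/h}(2e^{-\pi\ii k}\lambda),
\]
where $K_\beta(u)=\int_0^\infty e^{-u\cosh\theta}\cosh\beta\theta\,d\theta$ is the Bessel function. We use the formula \cite[7.3]{Wa}
\[
 K_\beta(u)=\sqrt{\frac\pi{2u}}\,\frac{e^{-u}}{\Gamma(\beta+\frac12)}\int_0^\infty e^{-r}r^{\beta-\frac12}\Big(1+\frac r{2u}\Big)^{\beta-\frac12}dr ,
\]
which for $\beta=1/h$ holds in the closed sector $|\arg u|\le\pi$. The argument of the integrand lies between $0$ and $(\frac12-\frac1h)\arg u$. So, $K_{1/h}(u)\ne0$ and $\arg K_{1/h}(u)=-\im u-q\arg u$ with $\frac1h\le q\le\frac12$. Therefore, on $\Sigma_k$, the central charges of $L_k$ and $L_{k+1}$ are nonzero, and their continuous arguments satisfy \eqref{eq: gap}. Lemma \ref{lem: chart} gives a lift over $\Sigma_k$. By the uniqueness in that lemma, its value at $t=0$ is $\sigma_0$.
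\end{proof}

\subsection{Nearby orbits}

We write $\partial_l=\partial/\partial y_l$.

\begin{prop}\label{prop: cone}
There are a closed ball $B$ centered at $y_*$ and a constant $A$ so that, for all $y\in B$ and $t\in\CC$, we have $t\cdot y\in\Omega$ and
\[
 \|(\partial_lZ)(t\cdot y)\|_{\Phi(t\cdot y)}\le A(1+|t|)^{h-d_l} .
\]
\end{prop}

\begin{proof}
It suffices to treat one sector $\Sigma_k$. Choose $B$ so that the points $a_E(y)$ stay within $\frac1{10}$ of $\pm2$ and the functions $C_E$ are nearly constant. For $E\in L_k$, $E'\in L_{k+1}$ and large $|t|$, \eqref{eq: Watson} shows that $Z(E),Z(E')\neq0$ at $t\cdot y$ and
\[
 \big|\log Z(E')-\log Z(E)-4|\lambda|e^{\ii\vartheta}\big|\le|\lambda|/5+O(1).
\]
Here the logarithms are continued from $y_*$, where they are fixed by \eqref{eq: gap}. So, there is a $T$ with the following property. Along each ray $|t|\ge T$, $\arg t$ fixed, the central charges satisfy
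\begin{enumerate}
\item the inequalities of Lemma \ref{lem: light} with $L=L_k$, if $\vartheta\le\pi/4$;
\item the inequalities of Lemma \ref{lem: separated} for $(L_k,L_{k+1})$, if $\pi/4\le\vartheta\le3\pi/4$;
\item the inequalities of Lemma \ref{lem: light} with $L=L_{k+1}$, if $\vartheta\ge3\pi/4$.
\end{enumerate}
By Proposition \ref{prop: orbit} and compactness we can shrink $B$ so that $t\cdot y\in\Omega$ for $|t|\le T$, and so that the objects of $L_k\cup L_{k+1}$ are stable when $|t|=T$.

Now follow the lift along the ray. In each case the lemma says that certain objects are stable as soon as they are semistable. By (S3) they stay stable for as long as the lift exists, and so \eqref{eq: norm bound} holds. Hence the speed is bounded on bounded intervals, and the lift continues forever by Lemma \ref{lem: lifting}(1). Finally, the derivative of $\log Z(t\cdot y)(E)$ in $y_l$ is $O(|\lambda|)$ by \eqref{eq: Watson}. It is equal to $t^{d_l}(\partial_lZ)(E)/Z(E)$. So, \eqref{eq: norm bound} gives the estimate.
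\end{proof}

\section{The stability space of the derived category}\label{sec: iso}

\subsection{Extension of the lift}

The two arguments of this subsection are versions of classical arguments about functions which are entire on many lines through a point; compare \cite{SW}.

\begin{prop}\label{prop: extension}
$\Omega=Y$. The map $\Phi:Y\to M_\infty$ is a local biholomorphism, and translation by $w\mathbf e$ corresponds to the action of $w\in\CC$.
\end{prop}

\begin{proof}
Let $g$ be a holomorphic function on $M_\infty$. Expand $g\circ\Phi$ at $0$ as $\sum g_j$, with $g_j$ weighted homogeneous of degree $j$. By Proposition \ref{prop: cone}, $g(\Phi(t\cdot y))=\sum t^jg_j(y)$ is holomorphic near $\CC\times B$. So, $\sup_B|g_j|^{1/j}\to0$. The polynomial $g_j$ has degree at most $j$. So, on the ball with the same center as $B$ and $R\ge1$ times its radius, $|g_j|\le R^j\sup_B|g_j|$. Therefore $\sum g_j$ is entire.

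By Proposition \ref{prop: Stein}, $M_\infty$ is a closed submanifold of some $\CC^m$, cut out by entire functions. We have shown that the germ of $\Phi$ extends to a holomorphic map $Y\to\CC^m$. By the identity theorem it takes values in $M_\infty$ and lifts $Z$. The remaining claims follow from Proposition \ref{prop: Jacobian} and the uniqueness of lifts.
\end{proof}

\begin{prop}\label{prop: growth}
For $y$ in a compact set and $t\ge1$ we have $\|(\partial_lZ)(t\cdot y)\|_{\Phi(t\cdot y)}=O(t^{h-d_l})$. So, $y\mapsto\Phi(t\cdot y)$ takes paths of unit speed in this set to paths of speed $O(\lambda)$.
\end{prop}

\begin{proof}
The function $u=\log\|\partial_lZ\|_\Phi$ is plurisubharmonic on $Y$. Put $y_w=y_*+w(y-y_*)$ and
\[
 H(a,b)=\max\{u(t\cdot y_w):|t|\le e^a,\ |w|\le e^b\}.
\]
This is a convex function on $\RR^2$. It is bounded above on the ray $(-b,b)$, $b\ge0$, since $t\cdot y_w$ is bounded there. So, it is nonincreasing on every parallel ray. Choose $b_0\geq0$, uniformly in $y$, so that $y_w\in B$ for $|w|\le e^{-b_0}$. For $a\ge0$, Proposition \ref{prop: cone} gives $H(a,0)\le H(a+b_0,-b_0)\le(h-d_l)a+O(1)$.
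\end{proof}

\subsection{Properness}

Suppose that the singular points $a_j$ of $y$ have distinct imaginary parts. Let $\alpha_j$ be the positive root which vanishes at $a_j$ along the horizontal ray to $+\infty$. We call the indecomposable module $X_j$ of class $\alpha_j$ the \emph{module of} $a_j$. We say that $y$ is \emph{generic} if the real parts of the $a_j$ are also distinct.

\begin{lem}\label{lem: lightest}
Let $y$ be generic, let $a$ be its rightmost singular point and let $X$ be the module of $a$. For large $t>0$, $X$ is $\Phi(t\cdot y)$-stable, and
\[
 \log m(X)+\pi\ii\phi(X)=-\lambda a+O(\log\lambda).
\]
\end{lem}

\begin{proof}
Number the singular points so that $\re a_1>\dots>\re a_n$ on a small ball $O$ around $y$. For a root $\beta$, let $j(\beta)$ be the largest $j$ for which $\alpha_j$ occurs in the expansion of $\beta$ in the basis $\alpha_1,\dots,\alpha_n$. By \eqref{eq: Watson}, uniformly for $y'\in O$,
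\begin{equation}\label{eq: all roots}
 \log Z(t\cdot y')(\beta)=-\lambda a_{j(\beta)}(y')+\log(t\lambda^{-1/2})+O(1).
\end{equation}

Consider the plurisubharmonic function $u=\log\omega(\Phi)+\log|\det dZ|$ on $Y$. By the definition of $\omega$ we have $e^u\le n!\prod_l\|\partial_lZ\|_\Phi$. So, on a ball centered at $0$ which contains $O$, the function $y'\mapsto u(t\cdot y')$ is at most $O(\log\lambda)$. Its mean over this ball is at least $u(0)$. Therefore its mean over $O$ is at least $-O(\log\lambda)$.

Suppose that $X=X_1$ is not stable at $\Phi(t\cdot y')$. Let $\beta_1,\dots,\beta_n$ be independent classes of stable objects, ordered so that $j(\beta_i)$ is nondecreasing. Then $j(\beta_i)\ge i$ for all $i$, and $j(\beta_1)\ge2$. By \eqref{eq: all roots} and Proposition \ref{prop: Jacobian},
\[
 u(t\cdot y')\le-\lambda\re(a_1-a_2)+O(\log\lambda).
\]
For large $t$ this cannot hold on all of $O$. So, $X$ is stable at $\Phi(t\cdot y')$ for some $y'\in O$.

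On the connected set $[t_0,\infty)\times O$, with $t_0$ large, $|Z(\alpha_1)|$ is the smallest value of $|Z|$ on a root. So, $X$ cannot be strictly semistable there. By (S3) it is stable on the whole set, and \eqref{eq: all roots} gives the formula.
\end{proof}

\begin{thm}{(Theorem \ref{thm A})}\label{thm: main}
The map $\Phi:Y\to\Stab(\cD)$ is biholomorphic.
\end{thm}

\begin{proof}
By (S1) and Proposition \ref{prop: extension} it suffices to show that $\Phi$ is proper. Suppose that $\Phi(y_m+w_m\mathbf e)$ converges, where the singular points of $y_m$ have sum zero. If the $y_m$ are bounded then so are the $w_m$. Otherwise we may assume that $y_m=t_m\cdot y_m'$ with $t_m\to+\infty$ and $y'_m\to y_\infty\ne0$.

For an indecomposable module $X$ put $\ell_X=\log m(X)+\pi\ii\phi^+(X)$. Then $\ell_X(\Phi(y_m))=-w_m+O(1)$. Let $y$ be a generic point within distance $\varepsilon$ of $y_\infty$. By Proposition \ref{prop: growth} and Lemma \ref{lem: Lipschitz},
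\[
 |\ell_X(\Phi(t_m\cdot y))+w_m|\le A\varepsilon\lambda_m
\]
for large $m$, with $A$ independent of $\varepsilon$. Let $a'$ and $a''$ be the rightmost and leftmost singular points of $y$. Apply Lemma \ref{lem: lightest} to the module of $a'$, and apply $m(X)\ge|Z(X)|$ and \eqref{eq: Watson} to the module of $a''$. We obtain
\[
 \limsup|w_m/\lambda_m-a'|\le A\varepsilon,\qquad\limsup\re(w_m/\lambda_m)\le\re a''+A\varepsilon .
\]
Let $a$ be any singular point of $y_\infty$ with maximal real part. By Lemma \ref{lem: singular points}(1) we can let $y\to y_\infty$ in such a way that $a'\to a$. The first inequality gives $w_m/\lambda_m\to a$. So, there is only one such $a$. The second shows that its real part is also minimal. Thus all singular points of $y_\infty$ are equal, hence zero. By Lemma \ref{lem: singular points}(1) this contradicts $y_\infty\neq0$.
\end{proof}

\begin{eg}
In type $A_n$, $Y$ is the space of polynomials $F=x^{n+1}+u_1x^{n-1}+\dots+u_n$, and after a rescaling $s_y(z)$ is the list of solutions of $F(x)=z$. Integrating \eqref{eq: thimble} by parts gives the central charges $\int e^{-F(x)}dx$ of \cite{HKK}. In every type, the functions $\alpha(s_y(z))$ are the periods of the holomorphic $2$-form on the level surfaces of a versal deformation $F$ of the Kleinian singularity. So, the central charges are the integrals $\int e^{-F}dx_1dx_2dx_3$.
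\end{eg}

\subsection{Exceptional sequences and the Garside element}

Over the sets of $n$ distinct points, the map of Lemma \ref{lem: singular points}(1) is a covering of degree $n!h^n/|W|$ \cite{Lo}, \cite{Be}. So, this is the number of Stokes regions, and each region is mapped isomorphically onto the convex set $\im a_1>\dots>\im a_n$. We now number the singular points in this way.

\begin{thm}{(Theorem \ref{thm B})}\label{thm: exc}
Let $y$ lie in a Stokes region and let $X_j$ be the module of $a_j$. Then $(X_1,\dots,X_n)$ is a complete exceptional sequence. For large $t>0$ these are the only $\Phi(t\cdot y)$-stable modules, and $\pi\phi(X_j)=-\lambda\im a_j+o(\lambda)$.
\end{thm}

\begin{proof}
The modules $X_j$ are constant on the region.

\underline{Claim}: $\pi\phi^\pm(X_j)=-\lambda\im a_j+o(\lambda)$ at $\Phi(t\cdot y)$.

Move the singular points horizontally, at constant speeds, to reach a generic point at which $a_j$ is rightmost. There the claim holds by Lemma \ref{lem: lightest}. Along the way the real parts are distinct except at finitely many times. Remove intervals of total length $\varepsilon$ around these times. On what remains, we can differentiate \eqref{eq: all roots}. Since the imaginary parts are constant, the arguments of the central charges of all roots have derivatives which are bounded independently of $t$. By Lemma \ref{lem: Lipschitz}, $\phi^\pm(X_j)$ changes by a bounded amount there. On the removed intervals it changes by $O(\varepsilon\lambda)$, by Proposition \ref{prop: growth}. This proves the claim.

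Fix a large $t$. Some stable object of phase $\phi^+(X_j)$ maps nontrivially to $X_j$. It is $F_j$ or $F_j[-1]$ for an indecomposable module $F_j$. By the claim, $\phi(F_{j+1})-\phi(F_j)$ is large. So, $(F_1,\dots,F_n)$ is a complete exceptional sequence, and by Lemma \ref{lem: separated} there are no other stable modules. Similarly, $X_j$ maps nontrivially to a stable object of phase $\phi^-(X_j)$, which by the claim is $F_j$ or $F_j[1]$. Thus $\phi^+(X_j)\le\phi(F_j)\le\phi^-(X_j)$. So, $X_j$ is an iterated extension of $F_j$, and $X_j=F_j$.
\end{proof}

As in \cite{IS}, the braid move $\sigma_i$ replaces $(E_i,E_{i+1})$ by $(E_i',E_i)$, where $E_i'$ is the unique module which makes the new sequence exceptional.

\begin{cor}\label{cor: braid}
Theorem \ref{thm: exc} gives a bijection from Stokes regions to complete exceptional sequences. When $a_i$ moves down past $a_{i+1}$ on its right, the sequence changes by $\sigma_i$. The map $y\mapsto e^{-\pi\ii/h}\cdot y$ changes it by $\Delta$.
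\end{cor}

\begin{proof}
In this motion, only the horizontal ray of $a_{i+1}$ is crossed by a singular point. So, the other $n-1$ modules are unchanged and $X_i$ moves to position $i+1$. This is $\sigma_i$. By transitivity of the braid group action \cite{CB}, every complete exceptional sequence occurs. The two sets have the same size \cite{De}, \cite{ONSFR}, so we have a bijection. Finally, the path $e^{-\ii\theta/h}\cdot y$, $0\le\theta\le\pi$, gives the singular points a clockwise half turn, whose braid is $\Delta$.
\end{proof}

\begin{eg}
For $A_2$, the singular points of $t\cdot y_*$ are $\pm2t^3$, and $t,-t$ give the same point up to translation. The three Stokes regions are represented by the sectors $\Sigma_0,\Sigma_1,\Sigma_2$. They are permuted cyclically by $\Delta=\sigma_1$, as are the three forests with two vertices in \cite{IS}.
\end{eg}

\section{The Calabi--Yau categories}\label{sec: CY}

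Now let $3\le N<\infty$, and put $\nu=(N-2)/2$ and $\kappa=1+\nu h$. We again begin with the Coxeter plane. Since the period map is now defined only outside the hyperplanes, we extend the lift by moving the plane.

\subsection{Periods and twists}

Let $\alpha_1,\dots,\alpha_n$ now denote the classes of the simple modules. Let $C$ be the chamber of the real space $\ii V_\RR$ on which all $\ii\alpha_j$ are positive. By \eqref{eq: Chebyshev}, $C$ contains the \emph{arc} $x(-\ii\vartheta)$, $0<\vartheta<\pi$. We call its ends $x(0)$ and $x(-\pi\ii)$ the \emph{corners}. We regard $C$ as a subset of the universal cover $\widetilde V$ of $V^{\reg}$. The Artin group $\Br=\pi_1(V^{\reg}/W)$ acts on $\widetilde V$. Its generator $g_j$ sends $x\in C$ to the end of the path from $x$ to $r_{\alpha_j}x$ along which $\alpha_j$ makes a counterclockwise half turn. On $\cD_N$ and $M_N$, $g_j$ acts by the spherical twist $T_j$ in the $j$th simple module \cite{ST}.

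For $x$ near the arc, let $s(z)$ be the lift of $\pi(x)+z\mathbf e$ with $s(0)=x$. For $E\in L_0\cup L_1$, let $a_E$ be the zero of $s(z)(E)^2$ found in section \ref{ss: one orbit}. We define $Z_N(x)\in V$ by
\begin{equation}\label{eq: twisted}
 Z_N(x)(E)=\ii\int_0^{a_E}z^{\nu-1}s(z)(E)\,dz ,
\end{equation}
with $\arg z$ near $0$ for $E\in L_0$ and near $\pi$ for $E\in L_1$. Up to constants, these are the periods of the holomorphic volume form of the $N$-dimensional Milnor fiber over a basis of vanishing cycles. We use the following known properties \cite{VG}, \cite{Gi}, \cite[Section 5]{Du}: $Z_N$ continues to a local biholomorphism $\widetilde V\to V$, it is homogeneous of degree $\kappa$, and
\begin{equation}\label{eq: Dunkl}
 \partial_u\partial_vZ_N=dZ_N(\Gamma_x(u,v)),\qquad\Gamma_x(u,v)=\nu\sum_{\alpha>0}\frac{\alpha(u)\alpha(v)}{\alpha(x)}\,\alpha^\vee
\end{equation}
for constant vectors $u,v$. This is a Dunkl system in the sense of \cite{CHL}.

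\begin{lem}\label{lem: monodromy}
\begin{enumerate}
\item $Z_N(g_jx)=Z_N(x)\circ T_j^{-1}$.
\item The element of $\Br$ given by the loop $e^{\ii\theta}x$, $0\le\theta\le2\pi$, acts on $M_N$ by raising all phases by $2\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $E\in L_0\cup L_1$ be the object at the vertex $j$. We work near the corner where its class vanishes. There $a_E$ is $\alpha_j(x)^2$ times a unit, and $Z_N(E)$ is $\alpha_j(x)^{N-1}$ times a unit. Along $g_j$, the point $a_E$ turns once around $0$. So, $Z_N(E)$ is multiplied by $(-1)^{N-1}$. If the vertex of $F\in L_0\cup L_1$ is neither equal nor adjacent to $j$, then $s(z)(F)$ is regular at $a_E$ and $Z_N(F)$ is unchanged.

If it is adjacent, then $a_E$ sweeps the path from $0$ to $a_F$ through an angle $\pi$. This adds to the path a loop around $a_E$, across which $s(z)(F)$ changes by $s(z)(E)$. On the loop, $\arg z=2\pi$ if $E\in L_0$ and $\arg z=\pi$ if $E\in L_1$. So, $Z_N(F)$ changes by $-(-1)^NZ_N(E)$ and $-Z_N(E)$ respectively. By \eqref{eq: Hom}, all of this agrees with $[T_j^{-1}F]=[F]-\chi(F,E)[E]$, where $\chi$ is the Euler form of $\cD_N$.

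(2) Let $T^{(k)}$ be the product of the twists in the objects of $L_k$. It sends $X_{i,k}$ to $X_{i,k}[1-N]$ and, by \eqref{eq: mesh}, $X_{j,k+1}$ to $X_{j,k-1}[1]$. So, $T=T^{(k)}T^{(k+1)}$ is independent of $k$ and sends each $X_{i,k}$ to $X_{i,k-2}[2-N]$. The loop is the $h$th power of the product of the generators. It acts as $T^h$, which agrees with $[-2\kappa]$ on the simple modules. The two actions on $M_N$ thus agree on the standard heart, and hence everywhere.
\end{proof}

Let $\cE$ be the quotient of $\{(x,\sigma)\in\widetilde V\times M_N:\sigma\text{ has central charge }Z_N(x)\}$ by the kernel of $\Br\to W$. Then $\cE\to V^{\reg}$ is a local homeomorphism of Hausdorff spaces, and $W\times\CC^*$ acts on it by Lemma \ref{lem: monodromy}. We want a global section of $\cE$. We use the norm $|v|_x=\max_\alpha|\alpha(v)/\alpha(x)|$, and by the \emph{$r$-ball} at $x$ we mean $\{x+v:|v|_x<r\}$. The \emph{dilatation} of $(x,\sigma)\in\cE$ is $\sup_v\|dZ_N(v)\|_\sigma/|v|_x$.

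\begin{lem}\label{lem: dilatation}
\begin{enumerate}
\item For each $A$ there is an $r>0$ so that every point of $\cE$ of dilatation at most $A$ extends to a section over the $r$-ball.
\item For each $0<r<1$ there is an $A$ so that every section over an $r$-ball has dilatation at most $A$ at the center.
\end{enumerate}
\end{lem}

\begin{proof}
Let $|u|_x,|v|_x\le1$ and put $q(\alpha)=\alpha(u)\alpha(v)/\alpha(x)$. For roots $\alpha,\beta$ write $\alpha'=r_\beta\alpha=\alpha-k\beta$. Then
\[
 q(\alpha)-q(\alpha')=k\frac{\alpha(u)}{\alpha(x)}\beta(v)+k\frac{\alpha'(v)}{\alpha'(x)}\Big(\beta(u)-\frac{\alpha(u)}{\alpha(x)}\beta(x)\Big)
\]
has absolute value at most $3|k\beta(x)|$. Since $\beta(\Gamma_x(u,v))$ is $\nu/4$ times the sum of $k(q(\alpha)-q(\alpha'))$ over all roots $\alpha$, we see that $|\Gamma_x(u,v)|_x$ is bounded independently of $x$. By \eqref{eq: Dunkl} and Gronwall's inequality, the map
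\[
 v\mapsto dZ_N(x)^{-1}\big(Z_N(x+v)-Z_N(x)\big)
\]
has derivative $1+O(|v|_x)$ for $|v|_x\le\frac12$, uniformly in $x$ for the norm $|\cdot|_x$. Now (1) follows from Lemma \ref{lem: lifting}(2). This map also has an inverse on a ball of uniform radius. So, (2) follows from Lemma \ref{lem: lifting}(3).
\end{proof}

\subsection{The Coxeter plane again}

The hyperplanes meet the projective line of $\Pi_0$ in $h$ points, which are the images of the corners under the dihedral group. We call $[v_0],[\bar v_0]$ the \emph{poles}. The meridians through the $h$ points cut the projective line into $h$ lunes. The \emph{basic lune} consists of the poles and the points $[x(\theta)]$, $-\pi\le\im\theta\le0$, other than the corners.

\begin{lem}\label{lem: lune}
$\cE$ has a section over the cone on the basic lune. On the arc, the objects of $L_0$ and $L_1$ are stable for this section, with phases $0$ and $N/2$.
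\end{lem}

\begin{proof}
The coordinate $w=2\cosh\theta$ identifies the interior of the lune with $\CC$ cut along $(-\infty,-2]$ and $[2,\infty)$. For $z=2\cos\vartheta$ with $0\le\re\vartheta\le\pi$, put $g(z)=\cos(\vartheta/h)/(2\cos(\vartheta/2))$. By \eqref{eq: Chebyshev} and integration by parts,
\[
 Z_N(X_{i,0})=\frac{2\mu_i}{\nu h}\,I(w),\qquad Z_N(X_{j,1})=\frac{2\mu_j}{\nu h}\,e^{\pi\ii N/2}I(-w),
\]
where
\[
 I(w)=(2-w)^{\nu+\frac12}\int_0^1r^\nu(1-r)^{-\frac12}g(w+r(2-w))\,dr .
\]
By Lemma \ref{lem: chart} it suffices to show that these numbers are nonzero and that the difference $\delta$ of their arguments lies in $(0,\pi N)$, also at the poles. Conjugating $w$ replaces $\delta$ by $\pi N-\delta$. So, let $w$ be in the closed lower half plane.

Let $\beta_\pm$ be the angle at $\pm2$ of the triangle with vertices $-2,2,w$. For $z$ between $w$ and $2$ we have $\im\vartheta\ge0$. So, $\arg\cos(q\vartheta)$ is nonincreasing for $0\le q\le\frac12$. Since $2\cos(\vartheta/2)=\sqrt{2+z}$, this gives $0\le\arg g(z)\le\beta_-/2$. Hence $I(w)\ne0$ and
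\[
 (\nu+\tfrac12)\beta_+\le\arg I(w)\le(\nu+\tfrac12)\beta_++\tfrac12\beta_- .
\]
The second inequality is strict if $\beta_->0$, because $g(2)>0$. The same bounds hold for $-\arg I(-w)$, with $\beta_+$ and $\beta_-$ exchanged. Since $\beta_++\beta_-\le\pi$, we get $0<\delta\le\pi N/2$, with equality on the arc. As $z\to\infty$ we have $g(z)\sim\frac12z^{1/h-1/2}$. So, as $w\to\infty$, $|I(\pm w)|/|w|^{\kappa/h}$ has a positive limit and $\delta\to\pi/h$. This is the statement at the pole.
\end{proof}

\begin{lem}\label{lem: corner}
This section extends to the regular points of a neighborhood of each corner in $V$. The corresponding lift of $Z_N$ is equivariant for those $g_j$ for which $\alpha_j$ vanishes at the corner.
\end{lem}

\begin{proof}
We treat $x(0)$; the other corner is similar. On the arc, the heart $\cH=\cP(-\frac14,\frac34]$ has the simple objects $X_{i,0}$, which we call light, and $X_{j,1}[-\lfloor N/2\rfloor]$, which we call heavy. The heavy ones have phase $0$ or $\frac12$. There are no graded morphisms between distinct light objects. So, for $k\in\ZZ^{I_0}$, repeated simple tilts at light objects give a well defined heart $\cH_k$. Its simple objects are the $X_{i,0}[k_i]$ and heavy objects whose classes agree with the old ones modulo light classes \cite{KQ}.

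Consider the points of $\widetilde V$ near the corner at which each $\alpha_i$, $i\in I_0$, has turned by less than $3\pi$ from $C$. By \eqref{eq: twisted}, as we approach the corner, the light central charges are nonzero and tend to $0$, while the heavy ones have the same limits as along the arc. At each such point there is a unique $k$ for which the continuous phases of the $X_{i,0}[k_i]$ lie in $(-\frac14,\frac34]$. Only finitely many $k$ occur. So, close to the corner, the heavy simple objects of $\cH_k$ have phases in $(-\frac14,\frac34)$, and $Z_N$ defines a stability condition with $\cP(-\frac14,\frac34]=\cH_k$.

This lift is continuous. Indeed, an object of phase $\frac34$ is a sum of light simple objects. So, a small deformation changes the heart by tilting at those light objects whose phases pass $\frac34$, and the new heart is again one of the $\cH_k$.

Along $g_i$, the phase of $X_{i,0}$ increases by $N-1$, and the heart is tilted $N-1$ times at the shifts of $X_{i,0}$. The result is $T_i\cH$ \cite[Section 8]{KQ}. By Lemma \ref{lem: monodromy}(1), the lift is $g_i$-equivariant at one point, hence wherever this makes sense. The $g_i$, $i\in I_0$, generate the local fundamental group. So, the lift defines a section of $\cE$ near the corner.
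\end{proof}

\begin{prop}\label{prop: plane}
The section extends to the regular points of a $\CC^*$-invariant neighborhood of $\Pi_0\smallsetminus0$.
\end{prop}

\begin{proof}
Transport the section from the basic lune to the other $h-1$ lunes by successive reflections in their sides. By Lemma \ref{lem: corner}, the sections on two successive lunes agree near their common corner. So, they agree along their common side, including the poles. The first and last sections then agree at both poles, and so they also agree along their common side. This gives a section over $\Pi_0\cap V^{\reg}$. It extends near the $h$ exceptional points by Lemma \ref{lem: corner}, and near the rest of the projective line by compactness.
\end{proof}

\subsection{Moving the plane}

\begin{prop}\label{prop: CY lift}
$Z_N$ has a $\Br$-equivariant lift $\Phi_N:\widetilde V\to M_N$ which extends the lift on the arc. Its dilatation is bounded.
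\end{prop}

\begin{proof}
It suffices to extend our section to $V^{\reg}$. Equivariance then follows from Lemma \ref{lem: corner} and the uniqueness of lifts, and the bound follows from Lemma \ref{lem: dilatation}(2). For $n=2$ there is nothing more to do. So, let $n\ge3$ and fix $x_*$ on the arc.

Let $G$ be the set of complex planes $\Pi\ni x_*$ on which no two positive roots are proportional. This is a connected manifold. Call $\Pi\in G$ \emph{good} if $\Pi^{\reg}=\Pi\cap V^{\reg}$ carries a section of bounded dilatation with the given value at $x_*$. By Proposition \ref{prop: plane} and Lemma \ref{lem: dilatation}(2), the planes in $G$ close to $\Pi_0$ are good.

\underline{Step 1}: If $\Pi$ is good then so are all nearby planes. The size of the neighborhood depends only on a bound for the dilatation, as long as $\Pi$ stays in a compact subset of $G$.

For $\Pi'$ near $\Pi$ there is a homogeneous homeomorphism $F:\Pi^{\reg}\to\Pi'^{\reg}$, fixing $x_*$, for which $|F(x)-x|_x$ is uniformly small. To construct it, take near each line $\Pi\cap\ker\alpha$ a linear map $\Pi\to\Pi'$ which is close to the inclusion and preserves $\alpha$, and interpolate. By Lemma \ref{lem: dilatation}(1), the section at $x$ extends to a ball of fixed radius. Evaluating at $F(x)$ gives a section over $\Pi'^{\reg}$. Its dilatation is bounded by Lemma \ref{lem: dilatation}(2).

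\underline{Step 2}: There is an $A$ so that, on every good plane,
\begin{equation}\label{eq: a priori}
 \|dZ_N(\xi_k(x))\|\le A|x|^{d_k-2},\qquad k=1,\dots,n .
\end{equation}

Here $|x|$ is a Hermitian norm. The left side is homogeneous of degree $d_k-2$. Since each $\alpha(\xi_k)/\alpha$ is a polynomial, \eqref{eq: a priori} holds with a constant depending on $\Pi$. Let $v\in\Pi$ be a unit vector orthogonal to $x_*$, and let $u(w)$ be the logarithm of the left side at $x_*+wv$. By Lemma \ref{lem: Lipschitz}(2) and its proof, $u$ is subharmonic outside finitely many points. It is bounded above near these, so it extends over them. Also $u(w)\le(d_k-2)\log|w|+O(1)$ at infinity. Near $x_*$, all our sections agree with one fixed local section. So, $u\le A_0$ for $|w|\le r_0$, with $A_0,r_0$ independent of $\Pi$. The maximum principle on $|w|>r_0$ gives $u(w)\le A_0+(d_k-2)\log|w/r_0|$. This proves \eqref{eq: a priori}.

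\underline{Step 3}: The fields $\xi_k$ are tangent to the hyperplanes, and their determinant is a multiple of $\prod_{\alpha>0}\alpha$. So, near a point which lies on at most one hyperplane, each $v$ with $|v|_x\le1$ is a combination of the $\xi_k(x)$ with bounded coefficients. By Step 2, the dilatation is thus uniformly bounded on the good planes in a compact subset of $G$. By Step 1, the set of good planes is open and closed in $G$. So, all planes in $G$ are good.

The sections on these planes form a section over the complement, in $V^{\reg}$, of finitely many hyperplanes through $x_*$. It is continuous by Step 1. By \eqref{eq: a priori}, its dilatation is bounded near each point of $V^{\reg}$. So, it extends over these hyperplanes by Lemma \ref{lem: dilatation}(1).
\end{proof}

\subsection{The real chamber}

On $C$ put $p_i=Z_N(X_{i,0})$ for $i\in I_0$ and $p_j=e^{-\pi\ii N/2}Z_N(X_{j,1})$ for $j\in I_1$.

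\begin{lem}\label{lem: chamber}
$p=(p_1,\dots,p_n)$ is a proper map $C\to\RR_{>0}^n$. At $\Phi_N(x)$, $x\in C$, we have $\sys\le\min p_j$ and $\omega\le n!/\prod p_j$.
\end{lem}

\begin{proof}
The map $\pi$ sends $\ii V_\RR$ into a real form of $Y$, which contains $\mathbf e$ by \eqref{eq: Chebyshev}. So, for $x\in C$ near the arc, $s(z)(E)^2$ is real for real $z$, and the $p_j$ are real by \eqref{eq: twisted}. By analytic continuation they are real on $C$. The subset of $C$ on which $L_0,L_1$ are stable of phases $0,N/2$ contains the arc. It is open and closed by (S3) and Lemma \ref{lem: chart}. So, the $p_j$ are positive on $C$, and the heart is the heart $\cH$ of Lemma \ref{lem: corner}. The central charges of its simple objects lie in a quadrant. So, the multiplicity of the $j$th simple object in $F\in\cH$ is at most $|Z(F)|/p_j$. The two inequalities follow.

Since $p$ is homogeneous of positive degree, it is proper if (a) it extends continuously to $\overline C$, (b) $p(x_0)\ne0$ for $0\neq x_0\in\overline C$, and (c) $p_j=0$ on the wall $\alpha_j=0$. We identify $\ii V_\RR$ with a Euclidean space and fix $u\in C$. Let $\eta$ be the gradient of a real linear combination of the $p_j$. By \eqref{eq: Dunkl},
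\[
 \partial_u\eta=\nu\sum_{\alpha>0}\frac{\alpha(u)}{\alpha(x)}\,\alpha(\eta)\,\alpha^\vee ,
\]
and along a line these gradients give all solutions. The matrix of the system is positive semidefinite on $C$. So, $|\eta(x)|\le|\eta(x+u)|$, and $\eta$ is bounded on bounded sets. This gives (a).

Along $x_0+ru$, the system has at most a simple pole at $r=0$, and the residue kills $x_0$. So, it has a solution $\eta$ which tends to $x_0$. By Euler's identity, the corresponding combination of the $p_j$ has the value $|x_0|^2/\kappa$ at $x_0$. This gives (b).

Along an open wall, \eqref{eq: Dunkl} has a logarithmic pole with exponents $0$ and $N-2$. So, the boundary values of $p_j$ on the wall are real analytic. On the wall $\alpha_j=0$ they vanish near the corner. This gives (c).
\end{proof}

\begin{thm}{(Theorem \ref{thm C})}\label{thm: CY}
The map $\Phi_N:\widetilde V\to\Stab^\circ(\cD_N)$ is biholomorphic.
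\end{thm}

\begin{proof}
Let $x\in V^{\reg}$. There are finitely many roots. So, there is a $\theta\in[0,\pi]$ with $|\im\alpha(e^{\ii\theta}x)|\ge\varepsilon|\alpha(x)|$ for all $\alpha$, where $\varepsilon>0$ does not depend on $x$. Rotate $x$ by $\theta$ and then shrink its real part to zero. This path ends at a point $x'\in WC$, and its length for the norms $|\cdot|_x$ is bounded independently of $x$.

The functions $\sys$ and $\omega$ are $\Br$-invariant. So, through $\Phi_N$, they define $W$-invariant functions on $V^{\reg}$. By Proposition \ref{prop: CY lift} and Lemma \ref{lem: Lipschitz}, their logarithms differ at $x$ and $x'$ by a bounded amount. So do the functions $\log|\alpha|$. By Lemma \ref{lem: chamber}, a subset of $V^{\reg}$ on which $\sys$ and $\omega$ are bounded away from zero is therefore relatively compact.

Now take a $C^1$ path in $M_N$ and a lift of a half open initial segment of it to $\widetilde V$. The image of the lift in $V^{\reg}$ lies in a compact set. Over this set, $\|dZ_N(v)\|/|v|_x$ is bounded away from zero. So, the lift has finite length and converges. Thus the local biholomorphism $\Phi_N$ has the path lifting property and is a covering. By (S1), $M_N$ is simply connected.
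\end{proof}

\subsection{Comments}

Our proofs do not tell which objects are stable at a given point of $V/W$. In type $A_n$ they are the saddle connections of a flat surface. In type $E$ one would like to read them off from the curve $s_y$. We have also not treated the complex values of $N$ considered in \cite{IQ}. Finally, for a Euclidean quiver the role of the Coxeter plane should be played by the Kronecker quiver. Can the same method identify the stability space with the universal cover of the orbit space of an extended affine Weyl group?

\end{document}
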